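\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Coalescence points and fluctuation exponents]{Coalescence points and the bounds $\chi\le 1/3$, $\xi\le 2/3$ for Euclidean first-passage percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a formula that expresses the derivative of the covariance of two passage times through the points where their geodesics merge and split. It holds for the Euclidean first-passage percolation model of Howard and Newman in every dimension $d\geq2$. We deduce that passage times over distance $n$ fluctuate by at most $n^{1/3+\eps}$, that geodesics wander by at most $n^{2/3+\eps}$, that Busemann increments are at most diffusive, and that geodesics started at distance $m$ travel at least $m^{3/2-\eps}$ before they coalesce. These are the exponents predicted in the plane. For $d\geq3$ the previous bounds on the first two exponents were $1/2$ and $3/4$. No exact solvability is used: translation invariance and the Mecke formula take the place of the Burke property.
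\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
This article concerns the fluctuations of passage times and the coalescence of geodesics in a random metric that is not exactly solvable. Passage times over distance $n$ are expected to fluctuate on a scale $n^{\chi}$, and geodesics to leave the straight line by $n^{\xi}$. Two geodesics that start at distance $m$ and head the same way should then coalesce after a distance $m^{1/\xi}$. In the plane the prediction is $\chi=1/3$ and $\xi=2/3$. It comes from the relation $\chi=2\xi-1$, which reflects the curvature of the limit shape \cite{Ch13}, and the relation $2\chi=\xi$, which says that Busemann functions are diffusive. In higher dimensions both exponents are expected to be smaller.

For planar last-passage percolation with exponential weights this picture is well established. Pimentel \cite{Pi} proved a duality between coalescence times and exit points. He deduced that coalescence times are at least of order $m^{3/2}$, sharpening a bound of W\"uthrich \cite{Wu}, and he gave a lower bound on their tail. Matching upper bounds followed in \cite{BaSaSl,SeSh}, and the coalescence time in the directed landscape is studied in \cite{GuQuXi,Zh}. These results depend on planarity and on exact solvability. In \cite{Pi} the solvable input is the Burke property, which makes Busemann functions random walks.

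Without such an input far less is known. The classical bounds are $\chi\leq1/2$ \cite{Ke} and, under a curvature assumption, $\xi\leq3/4$ \cite{NePi}. Howard and Newman \cite{HoNe97,HoNe01} introduced an isotropic model on a Poisson process, for which curvature is automatic, and proved both bounds for it in every dimension. The variance was later shown to be $O(n/\log n)$, on the lattice in \cite{BeKaSc} and for the Howard--Newman model in \cite{BeDaGr}. For isotropic models in the plane, Basu, Sidoravicius and Sly \cite{BaSiSl} proved concentration on the scale of the standard deviation and a form of $\chi=2\xi-1$, and announced a small power saving for the variance. For $d\geq3$ we know of no improvement of the exponents $1/2$ and $3/4$, for this model or for the lattice models.

We prove that, for the Howard--Newman model,
$$\chi\leq\frac13\qquad\text{and}\qquad\xi\leq\frac23\qquad\text{in every dimension }d\geq2$$
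(Theorem \ref{thm:exp}). We also show that Busemann increments are at most diffusive (Theorem \ref{thm:bus}). Finally, we extend the lower bounds of \cite{Pi} on coalescence times to this model and to all dimensions, up to $\eps$ in the exponents (Theorem \ref{thm:coal}).

The key is an exact formula (Theorem \ref{thm:cov}). Take two geodesics and translate the endpoints of one of them. The rate of change of the covariance of their passage times is the expectation of a sum with at most two terms, one for the point where the geodesics merge and one for the point where they split. Each term is a local quantity. Hence the covariance is essentially Lipschitz, and it is essentially constant once the geodesics are too far apart to meet. This gives $2\chi\leq\xi$.

The formulas closest to ours are those of Gu, Quastel and Xian \cite{GuQuXi} and of Zhang \cite{Zh}. They relate the derivative of the height covariance in the directed landscape to a coalescence probability, starting from solvable planar Brownian models. Bounding a variance by a transversal displacement, and that displacement by the variance, is the scheme of Cator and Groeneboom \cite{CaGr} and of Bal\'azs, Cator and Sepp\"al\"ainen \cite{BaCaSe}, where the first step comes from the Burke property. We obtain moments from an integration by parts formula in the manner of Stein's method \cite{Ch07}. Our treatment of the mean follows Alexander \cite{Al}, and our use of curvature follows \cite{NePi,HoNe01}. We prove no lower bounds on $\chi$ or $\xi$, and we do not treat lattice models.

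\subsection*{Overview}
Sections \ref{sec:cov} and \ref{sec:bounds} define the model and state the results. The proofs are in Section \ref{sec:proofs}. Section \ref{sec:final} contains a check of the formula and some open questions.

\subsection{Covariances and coalescence points}\label{sec:cov}
Fix $d\geq2$ and $\alpha>1$, and let $\eta$ be a Poisson process of intensity one in $\R^d$. A \emph{path} from $x$ to $y$ is a finite sequence $(p_0,\dots,p_k)$ with $p_0=x$, $p_k=y$ and $p_1,\dots,p_{k-1}\in\eta$, in which consecutive points are distinct. Its \emph{cost} is
$$\sum_{j=1}^k|p_j-p_{j-1}|^\alpha\,.$$
The \emph{passage time} $T(x,y)=T_\eta(x,y)$ is the infimum of the costs of paths from $x$ to $y$, and a \emph{geodesic} is a path that attains it. Geodesics exist, and for fixed endpoints the geodesic $\gamma(x,y)$ is a.s.\ unique (Lemmas \ref{lem:local} and \ref{lem:unique}). If $z\in\eta$ then $T(x,y)\leq T(x,z)+T(z,y)$, with equality when $z$ is a vertex of a geodesic from $x$ to $y$.

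Besides standard properties of Poisson processes, we use one fact from the literature \cite{HoNe97,HoNe01}: the \emph{time constant}
\begin{equation}\label{mu}
\mu:=\lim_{n\to\infty}\frac{\E\,T(0,ne_1)}{n}\quad\text{exists and}\quad 0<\mu<\infty\,.
\end{equation}
Here $e_1,\dots,e_d$ is the standard basis. Howard and Newman move $x$ and $y$ to the nearest points of $\eta$ before measuring the passage time. By Lemma \ref{lem:local}(c) this makes no difference to \eqref{mu} or to our bounds on passage times.

Let $\gamma$ be a geodesic and let $z\in\eta$ be a vertex of $\gamma$, with neighbours $p$ and $q$ along $\gamma$. The gradient of the cost of $\gamma$ with respect to the position of $z$ is
$$V_z(\gamma):=\alpha|z-p|^{\alpha-2}(z-p)+\alpha|z-q|^{\alpha-2}(z-q)\,.$$
We call it the \emph{force} at $z$. If $z$ is not a vertex of $\gamma$ we set $V_z(\gamma):=0$.

Now fix points $a\neq b$ and $a'\neq b'$ and a unit vector $e$. For $s\in\R$ put
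$$\gamma:=\gamma(a,b)\,,\quad F:=T(a,b)\,,\quad \gamma_s:=\gamma(a'+se,b'+se)\,,\quad G_s:=T(a'+se,b'+se)\,.$$
The points of $\eta$ common to $\gamma$ and $\gamma_s$ form a subpath of both (Lemma \ref{lem:unique}). Let $\mathcal C_s$ be the set of endpoints of this subpath. It has at most two elements, which we call the \emph{coalescence points}, and it is empty if the geodesics have no point of $\eta$ in common. For $z\in\eta$ let
$$m_z:=\min\big\{F(\eta\setminus\{z\})-F(\eta)\,,\ G_s(\eta\setminus\{z\})-G_s(\eta)\big\}$$
be the smaller of the two delays caused by deleting $z$.

\begin{thm}\label{thm:cov}
Let $\Phi\in C^1(\R)$ have a derivative of at most polynomial growth. Then $s\mapsto\E[\Phi(F)G_s]$ is locally absolutely continuous and, for almost every $s$,
\begin{equation}\label{cov}
\frac{d}{ds}\,\E\big[\Phi(F)\,G_s\big]=\E\sum_{z\in\mathcal C_s}\big(\Phi(F+m_z)-\Phi(F)\big)\;e\cdot\big(V_z(\gamma_s)-V_z(\gamma)\big)\,.
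\end{equation}
\end{thm}

Since $\E G_s$ does not depend on $s$, the choice $\Phi(u)=u$ gives the derivative of the covariance of $F$ and $G_s$.

\subsection*{A few words about the proof.}
Moving both endpoints of a geodesic is the same as moving all points of $\eta$ the other way. So $\partial_sG_s$ is minus the sum of the forces along $\gamma_s$ in direction $e$. The Mecke formula turns this sum into an integral over the position of one extra point. After two exact derivatives are subtracted, the integrand vanishes unless the extra point lies on both geodesics, and it is then proportional to the difference of the two forces. These forces agree wherever the geodesics run together. In contrast with the usual covariance representations, both geodesics live in the same environment, and this is what produces the cancellation.

\subsection{Upper bounds for the exponents and lower bounds for coalescence times}\label{sec:bounds}
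The following results hold for all $d\geq2$ and $\alpha>1$. We write $\|\cdot\|_p$ for the $L^p(\P)$ norm and $\R y$ for the line through $0$ and $y$.

\begin{thm}\label{thm:exp}
For every $\eps>0$ there is a random variable $Y$, with finite moments of all orders, such that the following holds almost surely. For all $x,y\in\R^d$,
\begin{equation}\label{chi}
\big|T(x,y)-\mu|x-y|\big|\leq Y\,(1+|x|+|y|)^{1/3+\eps}\,.
\end{equation}
For all $y\neq0$ and every vertex $z$ of a geodesic from $0$ to $y$,
\begin{equation}\label{xi}
\dist(z,\R y)\leq Y\,(1+|z|)^{2/3+\eps}\,.
\end{equation}
In particular, for $|x|\geq1$,
$$\Var T(0,x)\leq C_\eps|x|^{2/3+\eps}\qquad\text{and}\qquad\big|\E\,T(0,x)-\mu|x|\big|\leq C_\eps|x|^{1/3+\eps}\,.$$
\end{thm}

Busemann functions are limits of $T(x,y)-T(0,y)$ as $y\to\infty$. The next bound is uniform in $y$, so it applies to all of them.

\begin{thm}\label{thm:bus}
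For all $\eps>0$ and $p\geq1$ there is $C$ such that, for $|x|\geq1$,
\begin{equation}\label{bus}
\Big\|\sup_{y\in\R^d}\big|T(x,y)-T(0,y)-\mu\big(|y-x|-|y|\big)\big|\Big\|_p\leq C|x|^{1/2+\eps}\,.
\end{equation}
\end{thm}

To define coalescence times, take points $x,x',y$ with $|x-x'|=m$ and $|x-y|=|x'-y|=N$. Let $c$ be the first vertex of $\gamma(x,y)$ that belongs to $\gamma(x',y)$, and set
$$\tau_{m,N}:=|c-x|\,.$$
By isotropy, the law of $\tau_{m,N}$ depends only on $m$ and $N$.

\begin{thm}\label{thm:coal}
For all $\eps\in(0,1/3)$ and $p\geq1$ there are constants $C,c_0,r_0>0$ such that, for all $m\geq1$,
\begin{equation}\label{coal}
\P\big(\tau_{m,N}\leq m^{3/2-\eps}\big)\leq Cm^{-p}\qquad\text{if }N\geq m^{3/2}\,,
\end{equation}
and
\begin{equation}\label{tail}
\P\big(\tau_{m,N}>r\big)\geq c_0\,m\,r^{-2/3-\eps}\qquad\text{if }\max\{r_0,m^{3/2}\}\leq r\leq N/10\,.
\end{equation}
\end{thm}

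The constants do not depend on $N$. The bound \eqref{coal} also holds for semi-infinite geodesics with a common direction orthogonal to $x-x'$; see the end of Section \ref{sec:proofcoal}.

\section{Local estimates, integration by parts and scaling of geodesics}\label{sec:proofs}

Constants $C,c>0$ may depend on $d$, $\alpha$, $\eps$ and the order $p$ of a moment. The letter $Y$ denotes a random variable $Y\geq1$ with finite moments of all orders. It may depend on $\eps$ and change from line to line. Since $\eps>0$ is arbitrary, we replace fixed multiples of $\eps$ by $\eps$ without comment. We write $B(x,r)$ for the closed ball, and $\theta(x):=x/|x|$.

We will use the Mecke formula \cite[Theorem 4.1]{LaPe}:
\begin{equation}\label{mecke}
\E\sum_{z\in\eta}u(z,\eta)=\int_{\R^d}\E\,u(z,\eta\cup\{z\})\,dz\,.
\end{equation}
It holds for measurable $u\geq0$, and for signed $u$ if either side is finite for $|u|$.

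\subsection{Local estimates}
The two lemmas of this section are standard in substance; compare \cite{HoNe97,HoNe01}.

\begin{lem}\label{lem:local}
For every $\eps\in(0,1)$ there is $Y$ such that the following hold almost surely.
\begin{itemize}
\item[(a)] If $p$ and $q$ are neighbours on a geodesic, then $|p-q|\leq Y(1+|p|)^\eps$.
\item[(b)] If $R\geq1$ and $x,y\in B(0,R)$, then $T(x,y)\leq YR^{1+\eps}$, and every self-avoiding path from $x$ that leaves $B(0,YR^{1+\eps})$ costs more than $T(x,y)+1$. In particular, geodesics exist. Moreover, $T(x,y)\to\infty$ as $|y|\to\infty$.
\item[(c)] For all $x,x',y$, we have $T(x',y)\leq T(x,y)+\big(|x-x'|+Y(1+|x|)^\eps\big)^\alpha$.
\item[(d)] For all $x,y,z$, we have $T(x,y)\leq T(x,z)+T(z,y)+Y(1+|z|)^\eps$. Deleting a point $z$ from $\eta$ increases $T(x,y)$ by at most $Y(1+|z|)^\eps$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\beta:=\eps/(3\alpha)$. Let $K\geq1$ be the least integer such that, for all $z\in\R^d$, the ball $B(z,K(1+|z|)^\beta)$ contains a point of $\eta$ and the ball $B(z,1)$ contains at most $K(1+|z|)^\beta$ points of $\eta$. By Poisson tail bounds and a union bound over $\ZZ^d$, all moments of $K$ are finite.

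(a) Choose $\kappa>0$ with $2(1/2+\kappa)^\alpha<1$, and let $w$ be the midpoint of $p$ and $q$. A point of $\eta$ in $B(w,\kappa|p-q|)$ could be inserted between $p$ and $q$ to lower the cost. So there is none, and
$$\kappa|p-q|\leq K(1+|w|)^\beta\leq K(1+|p|)^\beta+K|p-q|^\beta\,.$$
This gives $|p-q|\leq Y(1+|p|)^\beta$.

(b) Divide the segment from $x$ to $y$ into at most $2R+1$ pieces of length at most one. Replace each division point by a point of $\eta$ within distance $K(1+R)^\beta$. This shows that $T(x,y)\leq CK^\alpha R^{1+\alpha\beta}$.

Now let $\rho\geq4R$, and follow a self-avoiding path from $x$ until it first leaves $B(0,\rho)$. Cut it into stretches, each ending at the first vertex at distance more than one from the start of the stretch. A complete stretch has at most $M:=K(1+\rho)^\beta+2$ edges and Euclidean length $\ell>1$. By Jensen's inequality it costs at least $\ell^\alpha M^{1-\alpha}\geq\ell M^{1-\alpha}$. The complete stretches have total length at least $\rho-R-1\geq\rho/2$. The path therefore costs at least $cK^{1-\alpha}\rho^{1-\alpha\beta}$. Since $(1+\alpha\beta)/(1-\alpha\beta)\leq1+\eps$, part (b) follows.

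For (c), replace $x$ by $x'$ in the first edge of a geodesic from $x$ to $y$. For (d), join the two neighbours of $z$ by a single edge. In both cases the extra cost is bounded by the estimate proved in (a).
\end{proof}

By (b), $T(x,y)$ is the minimum of the costs of finitely many paths, locally uniformly in $x$ and $y$. Each of these costs is a $C^1$ function of the vertices, because $\alpha>1$. Adding a point to $\eta$ increases $K$ by at most one. So the same is true in $\eta\cup\{z\}$, uniformly in $z$.

\begin{lem}\label{lem:unique}
For fixed $a\neq b$ the geodesic from $a$ to $b$ is a.s.\ unique. Suppose that two geodesics are each unique for their endpoints. Then the points of $\eta$ that they share form a subpath of both. If they have the same final point, they coincide from their first common vertex on.
\end{lem}

\begin{proof}
Geodesics are self-avoiding. The difference of the costs of two distinct self-avoiding paths from $a$ to $b$ is a non-constant real-analytic function of their interior vertices, on the connected set where all vertices are distinct. It vanishes on a Lebesgue null set, so uniqueness follows from the multivariate Mecke formula \cite[Theorem 4.4]{LaPe}.

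If two geodesics share the vertices $z$ and $z'$, then both pieces between $z$ and $z'$ cost $T(z,z')$. Exchanging the pieces produces geodesics again, so by uniqueness the pieces coincide. This proves the other two assertions.
\end{proof}

\subsection{Proof of the covariance formula}

\begin{proof}[Proof of \eqref{cov}]
In this proof $s$ ranges over a bounded interval, and $Y$ may depend on this interval and on the endpoints. By Lemma \ref{lem:local} and the definition of $K$, the passage times, the numbers of vertices of the geodesics, the forces and the delays $m_z$ are all bounded by $Y$. This justifies each use of Fubini's theorem and of \eqref{mecke} below.

\emph{Step 1: differentiation.} The function $s\mapsto G_s$ is locally Lipschitz. It is differentiable at every $s$ for which $\gamma_s$ is unique, and by Lemma \ref{lem:unique} and Fubini's theorem this is a.s.\ the case for almost every $s$. The cost of a path does not change when all its vertices, endpoints included, are translated together. Hence
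$$\partial_sG_s=-\sum_{z\in\eta}e\cdot V_z(\gamma_s)\,.$$
It follows that $s\mapsto\E[\Phi(F)G_s]$ is locally absolutely continuous, with derivative
\begin{equation}\label{step1}
I(s):=-\E\sum_{z\in\eta}\Phi(F)\,e\cdot V_z(\gamma_s)\,.
\end{equation}

\emph{Step 2: one extra point.} Fix $s$. For $z\in\R^d$ define the gains
$$f(z):=F(\eta)-F(\eta\cup\{z\})\,,\qquad g(z):=G_s(\eta)-G_s(\eta\cup\{z\})\,.$$
An optimal path in $\eta\cup\{z\}$ either avoids $z$ or visits it once. Thus
$$f(z)=\big(F(\eta)-T_\eta(a,z)-T_\eta(z,b)\big)^+\,,$$
and likewise for $g$. So $f$ and $g$ are nonnegative and Lipschitz, and by Lemma \ref{lem:local}(b) they have compact support.

By Lemma \ref{lem:unique} and \eqref{mecke}, for almost every $(z,\eta)$ both geodesics are unique in $\eta\cup\{z\}$. They then remain optimal when $z$ is moved slightly. Therefore
\begin{equation}\label{grad}
\nabla f(z)=-V_z(\gamma)\,,\qquad\nabla g(z)=-V_z(\gamma_s)\,,
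\end{equation}
where the geodesics are those of $\eta\cup\{z\}$. Applying \eqref{mecke} to \eqref{step1} gives
\begin{equation}\label{step2}
I(s)=\E\int_{\R^d}\Phi\big(F-f(z)\big)\,\partial_eg(z)\,dz\,,
\end{equation}
where $F=F(\eta)$ does not depend on $z$.

\emph{Step 3: two exact derivatives.} If $k$ is Lipschitz with compact support and $\Psi$ is continuous, then $\int\Psi(k)\,\partial_ek\,dz=0$. Taking $k=f$ and $k=f-g$ we get
$$\int\Phi(F-f)\,\partial_ef\,dz=0\,,\qquad\int\Phi\big(F-(f-g)^+\big)\,\partial_e(f-g)\,dz=0\,.$$
Since $(f-g)^+=f-\min\{f,g\}$, it follows that
\begin{equation}\label{step3}
\int\Phi(F-f)\,\partial_eg\,dz=\int\Big(\Phi\big(F-f+\min\{f,g\}\big)-\Phi(F-f)\Big)\,\partial_e(f-g)\,dz\,.
\end{equation}

\emph{Step 4: back to the points of $\eta$.} In the configuration $\eta\cup\{z\}$, the passage time from $a$ to $b$ is $F-f(z)$, and $m_z=\min\{f(z),g(z)\}$. By \eqref{grad}, $\partial_e(f-g)=e\cdot(V_z(\gamma_s)-V_z(\gamma))$. We insert \eqref{step3} into \eqref{step2} and read \eqref{mecke} from right to left:
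$$I(s)=\E\sum_{z\in\eta}\big(\Phi(F+m_z)-\Phi(F)\big)\;e\cdot\big(V_z(\gamma_s)-V_z(\gamma)\big)\,.$$
If $z$ is not on both geodesics, then $m_z=0$. If $z$ is an interior vertex of their common subpath, then it has the same two neighbours on both, and $V_z(\gamma_s)=V_z(\gamma)$. Only the terms with $z\in\mathcal C_s$ remain.
\end{proof}

\subsection{The inequality $2\chi\leq\xi$}
For real $n\geq1$ put
$$t(n):=\E\,T(0,ne_1)\,,\qquad X_n:=T(0,ne_1)-t(n)\,,$$
and let $W_n$ be the largest distance from a vertex of $\gamma(0,ne_1)$ to the line $\R e_1$.

\begin{lem}\label{lem:key}
For every $\eps>0$ and every integer $p\geq1$ there is $C$ such that, for $n\geq1$,
$$\|X_n\|_{2p}^2\leq Cn^\eps\big(1+\|W_n\|_{4p}\big)\,.$$
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:cov} with $a=a'=0$, $b=b'=ne_1$, $e=e_2$ and $\Phi(u)=(u-t(n))^{2p-1}$. Set
$$\varphi(s):=\E\big[X_n^{2p-1}\,(G_s-t(n))\big]\,.$$
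Then $\varphi(0)=\E X_n^{2p}$. The variable $G_s-t(n)$ is a translate of $X_n$ and has mean zero. The Poisson process is mixing under translations, so $\varphi(s)\to0$ as $s\to\infty$. Hence
\begin{equation}\label{integ}
\E X_n^{2p}\leq\int_0^\infty|\varphi'(s)|\,ds\,,
\end{equation}
and $\varphi'(s)$ is given by \eqref{cov}.

By Lemma \ref{lem:local}(b) the vertices of $\gamma$ lie in $B(0,Yn^{1+\eps})$. Parts (a) and (d) of that lemma then give $m_z+|V_z(\gamma)|\leq Yn^\eps$ for all $z\in\eta$. By translation invariance, $|V_z(\gamma_s)|\leq Y_sn^\eps$, where $Y_s$ has the law of $Y$. The sum in \eqref{cov} has at most two terms, so
$$|\varphi'(s)|\leq C\,\E\Big[\big(|X_n|+Yn^\eps\big)^{2p-2}\,Y(Y+Y_s)\,n^{2\eps}\;\mathbf 1\{\mathcal C_s\neq\emptyset\}\Big]\,.$$
By H\"older's inequality,
\begin{equation}\label{holder}
|\varphi'(s)|\leq Cn^{2\eps}\big(\|X_n\|_{2p}+n^\eps\big)^{2p-2}\,\P(\mathcal C_s\neq\emptyset)^{1/(2p)}\,.
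\end{equation}

The lines $\R e_1$ and $se_2+\R e_1$ are at distance $s$. If $\mathcal C_s\neq\emptyset$, one of the two geodesics must have a vertex at distance at least $s/2$ from its own line. Thus $\P(\mathcal C_s\neq\emptyset)\leq2\P(W_n\geq s/2)$, and Markov's inequality gives
$$\int_0^\infty\P(\mathcal C_s\neq\emptyset)^{1/(2p)}\,ds\leq2\int_0^\infty\min\Big\{1,\frac{4\|W_n\|_{4p}^2}{s^2}\Big\}\,ds=8\|W_n\|_{4p}\,.$$
With \eqref{integ} and \eqref{holder} this yields
$$\|X_n\|_{2p}^{2p}\leq Cn^{2\eps}\big(\|X_n\|_{2p}+n^\eps\big)^{2p-2}\,\|W_n\|_{4p}\,.$$
So either $\|X_n\|_{2p}\leq n^\eps$, or $\|X_n\|_{2p}^2\leq Cn^{2\eps}\|W_n\|_{4p}$.
\end{proof}

\subsection{The mean and the curvature}
For $\chi\in(0,1]$, we say that $H(\chi)$ holds if for all $\eps>0$ and $p\geq1$ there is $C$ such that
$$\big\|T(0,ne_1)-\mu n\big\|_p\leq Cn^{\chi+\eps}\qquad\text{for all }n\geq1\,.$$
The next lemma passes from concentration around the mean to $H(\chi)$.

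\begin{lem}\label{lem:mean}
Let $\chi\in(0,1)$. Suppose that for all $\eps>0$ and $p\geq1$ there is $C$ such that $\|X_n\|_p\leq Cn^{\chi+\eps}$ for $n\geq1$. Then $H(\chi)$ holds.
\end{lem}

\begin{proof}
Lemma \ref{lem:local}(d) gives $t(2n)\leq2t(n)+Cn^\eps$.

For the opposite inequality, let $y:=2ne_1$ and consider $\gamma(0,y)$. Let $z$ be the vertex just before its first vertex of norm at least $n$. Let $z'$ be its last vertex with $|z'-y|\geq n$. Since $|z|<n$ we have $|z-y|>n$, so $z$ does not come after $z'$. Hence $T(0,y)\geq T(0,z)+T(z',y)$. By Lemma \ref{lem:local}(a), $z$ and $z'$ lie within $Yn^\eps$ of the spheres of radius $n$ around $0$ and $y$, respectively. By Lemma \ref{lem:local}(c),
$$T(0,y)\geq\min_{|u|=n}T(0,u)+\min_{|u-y|=n}T(u,y)-Yn^\eps\,.$$
Using (c) again, we may restrict each minimum to a net of at most $Cn^{d-1}$ points on its sphere. By isotropy, each of the resulting passage times has the law of $t(n)+X_n$. The maximum of $Cn^{d-1}$ copies of $|X_n|$ has mean at most $Cn^{(d-1)/p}\|X_n\|_p$. Taking $p$ large we obtain $t(2n)\geq2t(n)-Cn^{\chi+\eps}$.

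We have shown that
$$\Big|\frac{t(2n)}{2n}-\frac{t(n)}{n}\Big|\leq Cn^{\chi+\eps-1}\,.$$
Take $\eps<1-\chi$ and sum over $n,2n,4n,\dots$. By \eqref{mu}, $|t(n)-\mu n|\leq Cn^{\chi+\eps}$.
\end{proof}

\begin{lem}\label{lem:curv}
Suppose that $H(\chi)$ holds, and let $\eps>0$. Then there is $Y$ such that, almost surely,
\begin{equation}\label{global}
\big|T(x,y)-\mu|x-y|\big|\leq Y(1+|x|+|y|)^{\chi+\eps}\qquad\text{for all }x,y\in\R^d\,,
\end{equation}
and, for all $y\neq0$ and every vertex $z\neq0$ of a geodesic from $0$ to $y$,
\begin{equation}\label{angle}
|z|\,\big|\theta(z)-\theta(y)\big|^2\leq Y(1+|y|+|z|)^{\chi+\eps}\,.
\end{equation}
Moreover, $\|W_n\|_p\leq Cn^{(1+\chi)/2+\eps}$ for all $p\geq1$ and $n\geq1$.
\end{lem}

\beg{proof}
By $H(\chi)$ and isotropy, the sum
$$\sum_{x,y\in\ZZ^d}\E\bigg(\frac{\big|T(x,y)-\mu|x-y|\big|}{(1+|x|+|y|)^{\chi+\eps}}\bigg)^p$$
is finite for all large $p$. This proves \eqref{global} on $\ZZ^d$, and Lemma \ref{lem:local}(c) extends it to $\R^d$.

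If $z$ is a vertex of a geodesic from $0$ to $y$, then $T(0,z)+T(z,y)=T(0,y)$. Three applications of \eqref{global} give
$$|z|+|y-z|-|y|\leq Y(1+|y|+|z|)^{\chi+\eps}\,,$$
where we used $\mu>0$. Since $|y|\leq z\cdot\theta(y)+|y-z|$, the left side is at least
$$|z|-z\cdot\theta(y)=\tfrac12|z|\,|\theta(z)-\theta(y)|^2\,.$$
This proves \eqref{angle}.

Finally, $\dist(z,\R y)\leq|z|\,|\theta(z)-\theta(y)|$. For $y=ne_1$ we have $|z|\leq Yn^{1+\eps}$ by Lemma \ref{lem:local}(b). So \eqref{angle} gives $W_n^2\leq Yn^{1+\chi+\eps}$.
\end{proof}

\subsection{Proof of the upper bounds}

\begin{proof}[Proof of \eqref{chi}]
By Lemma \ref{lem:local}(b), $H(1)$ holds. Suppose that $H(\chi)$ holds for some $\chi\in(0,1]$. Lemma \ref{lem:curv} gives $\|W_n\|_p\leq Cn^{(1+\chi)/2+\eps}$ for all $p$ and $\eps$. Lemma \ref{lem:key} then gives $\|X_n\|_p\leq Cn^{(1+\chi)/4+\eps}$ for all $p$ and $\eps$. Since $(1+\chi)/4<1$, Lemma \ref{lem:mean} applies. Thus
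$$H(\chi)\ \Longrightarrow\ H\Big(\frac{1+\chi}{4}\Big)\,.$$
By induction, $H\big(\frac13+\frac23\,4^{-k}\big)$ holds for every $k\geq0$. As $\eps$ is arbitrary in the definition of $H$, this is $H(1/3)$. Now \eqref{chi} is \eqref{global} with $\chi=1/3$. The bounds on the variance and the mean follow from $H(1/3)$.
\end{proof}

\begin{proof}[Proof of \eqref{xi}]
We may assume that $|z|\geq1$ and $\eps<1/3$. We prove the stronger bound
\begin{equation}\label{straight}
|\theta(z)-\theta(y)|\leq Y|z|^{-1/3+\eps}\,.
\end{equation}
Set $z_0:=z$. If $z_j\neq y$, let $z_{j+1}$ be the first vertex after $z_j$ of norm at least $2|z_j|$, or $y$ if there is no such vertex. The sequence ends at some $z_J=y$, and $|z_j|\geq2^j|z|$ for $j<J$. By Lemma \ref{lem:local}(a), $|z_{j+1}|\leq Y|z_j|$.

The initial piece of the geodesic up to $z_{j+1}$ is a geodesic from $0$ to $z_{j+1}$, and it contains $z_j$. By \eqref{angle} with $\chi=1/3$,
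$$|\theta(z_j)-\theta(z_{j+1})|\leq Y|z_j|^{-1/3+\eps}\leq Y\big(2^j|z|\big)^{-1/3+\eps}\,,$$
with one $Y$ for all $j$, $z$ and $y$. Summing over $j<J$ proves \eqref{straight}, and \eqref{xi} follows.
\end{proof}

\begin{proof}[Proof of \eqref{bus}]
Let $m:=|x|$ and $r:=m^{3/2}$. The roles of $0$ and $x$ are symmetric, so it suffices to prove that, for all $y$,
\begin{equation}\label{onesided}
T(x,y)-T(0,y)\leq\mu\big(|y-x|-|y|\big)+Ym^{1/2+\eps}\,.
\end{equation}
If $|y|\leq r$, this follows from \eqref{chi}. Otherwise let $z$ be the first vertex with $|z|\geq r$ of a geodesic from $0$ to $y$. By Lemma \ref{lem:local}(a), $|z|\leq Yr$. We have $T(0,y)=T(0,z)+T(z,y)$ and $T(x,y)\leq T(x,z)+T(z,y)$. Hence, by \eqref{chi},
$$T(x,y)-T(0,y)\leq T(x,z)-T(0,z)\leq\mu\big(|z-x|-|z|\big)+Yr^{1/3+\eps}\,.$$
Elementary geometry gives
$$|z-x|-|z|\leq-x\cdot\theta(z)+\frac{m^2}{2r}\,,\qquad|y-x|-|y|\geq-x\cdot\theta(y)\,.$$
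With \eqref{straight}, we get
$$T(x,y)-T(0,y)-\mu\big(|y-x|-|y|\big)\leq Y\Big(mr^{-1/3+\eps}+\frac{m^2}{r}+r^{1/3+\eps}\Big)\,.$$
Since $r=m^{3/2}$, this is \eqref{onesided}.
\end{proof}

\subsection{Proof of the lower bounds}\label{sec:proofcoal}
Both bounds come from the following observation. Let $x$ and $x'$ be at distance $N$ from $y$, and let $\phi\leq\pi/2$ be the angle they form at $y$. Let $1\leq\rho\leq N/2$. Denote by $E_\rho(x,x')$ the event that $\gamma(x,y)$ and $\gamma(x',y)$ have a common vertex within distance $\rho$ of both $x$ and $x'$.

Such a vertex is at distance at least $N/2$ from $y$. So the sum of its distances to the line through $x,y$ and the line through $x',y$ is at least $N\phi/\pi$. Apply \eqref{xi}, translated to $x$ and to $x'$, and then Markov's inequality. For all $\delta>0$ and $q\geq1$ we obtain
\begin{equation}\label{meet}
\P\big(E_\rho(x,x')\big)\leq C_{\delta,q}\Big(\frac{\rho^{2/3+\delta}}{N\phi}\Big)^q\,.
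\end{equation}
Note also that if $|x-x'|=m\leq N$, then $m\leq N\phi\leq\pi m/2$.

\begin{proof}[Proof of \eqref{coal}]
We may assume that $m$ is large. Then $\rho:=2m^{3/2-\eps}\leq N/2$, and the event $\{\tau_{m,N}\leq m^{3/2-\eps}\}$ is contained in $E_\rho(x,x')$. Choose $\delta$ with $(3/2-\eps)(2/3+\delta)<1$, and apply \eqref{meet} with $q$ large.
\end{proof}

\begin{proof}[Proof of \eqref{tail}]
Let $M:=\lceil r^{2/3+\eps}/m\rceil$. Since $m\leq r^{2/3}$,
$$r^{2/3+\eps}\leq Mm\leq2r^{2/3+\eps}\leq2r\,.$$
Place $x_0,\dots,x_M$ in order on a circle of radius $N$ centred at $y$, with $|x_j-x_{j+1}|=m$. The angle $\phi$ between $x_0$ and $x_M$ satisfies $Mm\leq N\phi\leq\pi Mm/2$, so $\phi\leq\pi/10$.

Let $c_j$ be the first common vertex of $\gamma(x_j,y)$ and $\gamma(x_{j+1},y)$. By isotropy, $|c_j-x_j|$ has the law of $\tau_{m,N}$. One of $c_0,\dots,c_{M-1}$ lies on all $M+1$ geodesics. Indeed, if $c_i$ lies on the geodesics from $x_0,\dots,x_j$, then $c_i$ and $c_j$ both lie on $\gamma(x_j,y)$. By Lemma \ref{lem:unique}, the later of the two lies on the geodesics from $x_0,\dots,x_{j+1}$.

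If $|c_j-x_j|\leq r$ for all $j<M$, this common vertex is within $r+Mm\leq3r$ of both $x_0$ and $x_M$. So $E_{3r}(x_0,x_M)$ occurs. By \eqref{meet} with $\delta=\eps/2$, this event has probability at most $1/2$ once $r\geq r_0$. A union bound gives $M\,\P(\tau_{m,N}>r)\geq1/2$, which implies \eqref{tail}.
\end{proof}

The variable $Y$ in \eqref{xi} does not depend on $y$. Letting $y\to\infty$ along the path, we see that every vertex $z$ of a semi-infinite geodesic from $0$ with asymptotic direction $u$ satisfies $\dist(z,\R u)\leq Y(1+|z|)^{2/3+\eps}$. Now let $|x-x'|=m$ and let $u$ be orthogonal to $x-x'$. The lines $x+\R u$ and $x'+\R u$ are at distance $m$. As in the proof of \eqref{coal}, with probability at least $1-Cm^{-p}$, no two semi-infinite geodesics from $x$ and $x'$ with direction $u$ share a vertex within distance $m^{3/2-\eps}$ of $x$.

\section{Final comments}\label{sec:final}

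\subsection{A check in dimension one}
The signs and constants in \eqref{cov} can be tested with $d=1$, $\alpha=2$ and $\Phi(u)=u$. Take $F=T(0,n)$ and $G_s=T(s,n+s)$ with $1\ll s\ll n$. The passage time is a sum of squared gaps. Its variance per unit length is asymptotically $\Var(A^2-2A)=8$, where $A$ is a standard exponential variable. So the covariance of $F$ and $G_s$ has slope $-8$ in $s$.

The geodesics merge at the first point $z$ of $\eta$ after $s$. Let $A_1$ be the distance from $s$ back to the previous point of $\eta$, let $A_2=z-s$, and let $A_3$ be the gap after $z$. These are independent standard exponential variables. We have $m_z=2A_2A_3$, and the difference of the forces is $-2A_1$. The merging point thus contributes $-4$ to \eqref{cov}, and by symmetry so does the splitting point.

\subsection{Sharpness}
In the plane, the exponents in Theorems \ref{thm:exp}, \ref{thm:bus} and \ref{thm:coal} are expected to be optimal. For $d\geq3$ they are expected not to be. In Lemma \ref{lem:key} we used only the size of the force at a coalescence point and ignored its direction. Two planar geodesics tend to keep their order until they merge, whereas in higher dimensions they can wind around each other. It is natural to expect that the mean force in \eqref{cov} then decays as a power of $s$ between the microscopic scale and the wandering scale. A proof of such a decay would give $\chi<1/3$ for $d\geq3$.

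\subsection{Other models}
Theorem \ref{thm:cov} uses invariance under continuous translations, the Mecke formula and the smoothness of the cost. Isotropy enters only afterwards, through the curvature of the limit shape. On $\ZZ^d$ there are no continuous translations, and we do not know a substitute for \eqref{cov} for general weights.

\end{document}
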